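\documentclass[12pt, a4paper]{article}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ser}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}
\newenvironment{prfn}[1]{\noindent {\it Proof of #1} \ }{\hfill $\Box$\medskip}

\begin{document}
\title{Root Systems of Integrable Evolutionary Partial Differential Equations}
\author{Claude}
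\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study evolutionary systems of any order and with any number of components, whose
leading coefficient matrix has distinct nonzero eigenvalues and which possess
non-degenerate symmetries of arbitrarily high order. No polynomiality, homogeneity,
Hamiltonian structure or Lax pair is assumed. We prove that such a system, if it has
infinitely many independent canonical conservation laws, determines a nonempty
collection of root systems with regular automorphisms, and that the eigenspaces of these
automorphisms give the orders and the dispersion laws of a commutative family of its
symmetries. It follows that the system belongs to a hierarchy containing a flow of order
$2$, $3$ or $5$, except possibly in one case attached to $E_8$, where there is a flow of
order $7$. The symmetries are obtained as the structure flows of certain quasi-local
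formal solutions.
\end{abstract}

\tableofcontents

\section{Introduction}

Drinfeld and Sokolov attached to each affine Lie algebra a hierarchy of commuting
evolutionary PDEs \cite{DS}. The flows of the hierarchy are labelled by the exponents of
the algebra, and their dispersion laws are expressed through its roots. This construction
and its variants account for a large part of the known soliton equations. The converse
problem asks whether a root system must be present as soon as a system is integrable. It
is a part of the problem of global classification, which is to describe the integrable
systems of all orders at once \cite{MNW1}.

In the present paper we consider this problem for systems
\begin{equation}\label{sys}
u_t=F(x,u,u_1,\dots,u_n),\qquad u=(u^1,\dots,u^N),\quad u_j=\p_x^ju,\quad n\ge2,
\end{equation}
with analytic right hand side, whose {\em separant} $A=\p F/\p u_n$ has distinct nonzero
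eigenvalues. This is the standard setting of the symmetry approach for systems \cite{MSY}.
Symmetries of high order give rise to $N$ series of canonical conservation laws, and the
system is called S-integrable if infinitely many of these laws are independent. This
condition separates the soliton equations from the linear ones and from equations of
Burgers type, see \cite{HS}.

The first global result is due to Sanders and Wang \cite{SW1}. They proved that a
hierarchy of scalar polynomial equations, homogeneous with positive weights, contains a
flow of order $2$, $3$ or $5$; non-polynomial scalar equations are discussed in
\cite{MS,BM}. For $N=2$ the ratio of the eigenvalues of the separant is an additional
invariant. Polynomial systems with two components were studied by symbolic and number
theoretic methods in \cite{BSW,SW2,vdK}, and by Mikhailov, Novikov and Wang in
\cite{MNW1,MNW2}. The recent paper \cite{MNW2}, which is the closest to ours, includes
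classification lists of homogeneous two-component systems of orders $3$ and $5$. We do not
know of a global result for $N\ge3$, even for polynomial systems, or of one for general
non-polynomial systems with $N=2$.

To treat the general case one has to deal with the following points:
\begin{itemize}
\item The system may have no constant solution, so there is no linear system with constant
coefficients on which to base the symbolic method.
\item The dispersion laws of the symmetries form $N$ unknown sequences, and the number of
possible resonances among them grows with $N$.
\item Symmetries of low order must be constructed, although only symmetries of high order
are given.
\end{itemize}

Our approach resembles an idea of Liu and Zhang \cite{LZ}. To describe the Hamiltonian
structures produced by reciprocal transformations, they adjoin to the differential
polynomials a single nonlocal variable $\zeta$ with prescribed derivative, and work with
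{\em quasi-local} objects $P_0+\zeta X$. They show that when such a structure belongs to an
evolutionary system, the coefficient $X$ is a local symmetry of the system. Following
\cite{FP}, they call it the {\em structure flow}. We have no Hamiltonian structure at our
disposal, but there is another source of quasi-local objects. Two high frequency waves
with opposite phases, travelling on an arbitrary solution of \eqref{sys}, produce a
resonant response whose finite part is
\begin{equation}\label{ql}
T_0(z)+\zeta\,K(z).
\end{equation}
Here $z$ is the frequency, $T_0$ and $K$ are local, and $\zeta$ is the new spatial
variable of a reciprocal transformation made of canonical conservation laws. The structure
flow $K(z)$ is a generating series of symmetries. Its action on a third wave turns out to
be described by a coroot.

In this way we obtain root systems $\Phi$ with automorphisms $\sigma$ that are regular in
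the sense of Springer \cite{Sp}. The orbits of $\sigma$ in $\Phi$ label eigenvalues of the
separant. For a symmetry of order $m$ the eigenvalue labelled by a root $\al$ is
\[
h(\al)/\rho(\al)^m,
\]
where $h$ and $\rho$ are eigenvectors of $\sigma$ with eigenvalues $\eta^m$ and $\eta$,
and $\eta$ is a root of unity. Every eigenvector $h$ occurs (Theorem \ref{thm-main}). This
gives a bound, independent of $N$, for the order at which a hierarchy starts (Theorem
\ref{thm-order}). These results concern orders and dispersion laws. They do not provide a
list of the systems themselves.

Several ingredients of the proof come from elsewhere. Formal diagonalization and formal
symmetries are taken from \cite{IS,MSY}, and formal waves from \cite{CLL}. The study of
integrability through resonances goes back to Zakharov and Schulman \cite{ZS}, and common
factors of resonance polynomials are the main tool of \cite{SW1,BSW}. That three-wave
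resonances are sums of roots is Dorey's fusing rule in affine Toda field theory \cite{Do},
and the relation between the residues of tree amplitudes and root systems is studied in
that context in \cite{DP}.

The paper is arranged as follows. In Section 2 we recall formal waves, state the two main
theorems, and locate the poles of the multi-wave solutions. In Section 3 we construct the
structure flows and show that S-integrability makes them nontrivial. In Section 4 we derive
the axioms of a root system from a factorization property of the three-wave solution, and
complete the proofs. Section 5 contains examples, and Section 6 some remaining questions.

\section{Multi-wave solutions}

\subsection{Formal waves}

Fix a point of the infinite jet space at which $F$ is holomorphic and the eigenvalues
$\lambda_1,\dots,\lambda_N$ of $A$ are distinct and nonzero. Let $\K$ be the field of
germs at this point of meromorphic functions of finitely many of the variables $x,u^i_j$.
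It contains the functions $\lambda_a$ and $\rho_a=\lambda_a^{-1/n}$. We denote by $\p$ the
total $x$-derivative, whose kernel is $\C$, and by $f_*=\sum_j(\p f/\p u_j)\p^j$ the
Fr\'echet derivative of $f$. Put $L=F_*$ and $\p_tf=f_*F$. If $Y=\sum y_j\p^j$ is a
differential operator, we write $Y^p=\sum y_j(\p+p)^j$.

A {\em symmetry} is an element $G\in\K^N$ such that $\p_tG=LG$. Given $G$, we put $M=G_*$
and $\p_sf=f_*G$; then $[\p_t-L,\p_s-M]=0$. The space of symmetries of order at most $m$
is denoted by $\Sym_m$. A symmetry of order $m$ is {\em non-degenerate} if
$\det(\p G/\p u_m)\ne0$.

\begin{dfn}
The system \eqref{sys} is called integrable if it has non-degenerate symmetries of
arbitrarily high order.
\end{dfn}

From now on the system is assumed to be integrable. The next lemma is well known
\cite{IS,MSY}; we recall its proof.

\begin{lem}\label{lem-diag}
i) There is an invertible matrix operator $U=\sum_{j\ge0}U_j\p^{-j}$ over $\K$, with one
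entry in each column equal to $1$, such that for every symmetry
\[
U^{-1}(\p_t-L)U=\p_t-\diag(L_a),\qquad U^{-1}(\p_s-M)U=\p_s-\diag(M_a).
\]
The $a$-th column $e_a$ of $U_0$ satisfies $Ae_a=\lambda_ae_a$.

ii) The equation $\p_t(Y)=[L_a,Y]$ has a solution $R_a=\rho_a^{-1}\p+\cdots$ in
$\K((\p^{-1}))$, and its solutions form the field $\C((R_a^{-1}))$.
\end{lem}
\begin{prf}
Choose $U_0$ so as to diagonalize $A$. Since the $\lambda_a$ are distinct, the
off-diagonal terms of lower order can be removed one by one. Multiplication on the right
by a diagonal operator normalizes the columns. The off-diagonal part $Y$ of the transformed
$M$ satisfies $\p_t(Y)=[\diag(L_a),Y]$, and the leading term of this equation shows that
$Y=0$.

Consider the derivation $\mathcal{E}(Y)=\p_t(Y)-[L_a,Y]$. If
$Y=b\rho_a^{-k}\p^k+\cdots$, then
\begin{equation}\label{lead}
\mathcal{E}(Y)=-n\rho_a^{-n-k}\p(b)\,\p^{k+n-1}+\cdots.
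\end{equation}
For a non-degenerate symmetry of order $m\ge2$, the operator $M_a$ has order $m$ and
$\mathcal{E}(M_a)=\p_s(L_a)$ has order at most $n$. So a constant multiple of $M_a$ has an
$m$-th root $R^{(m)}=\rho_a^{-1}\p+\cdots$, and $\mathcal{E}(R^{(m)})$ has order at most
$n+1-m$. If $m'>m$, repeated use of \eqref{lead} gives a Laurent polynomial
$f(z)=z+O(1)$ over $\C$ such that $R^{(m)}-f(R^{(m')})$ has order at most $2-m$. After
these changes the operators $R^{(m)}$ converge to a solution. The last assertion also
follows from \eqref{lead}.
\end{prf}

We identify the left module $\K((\p^{-1}))$ with $\K((z^{-1}))\psi_a$ by sending $fR_a^j$
to $fz^j\psi_a$, and let $\p_t$ and $\p_s$ act on it by $Y\mapsto\p_t(Y)+YL_a$ and
$Y\mapsto\p_s(Y)+YM_a$. These actions commute with $\p$ and with each other. By Lemma
\ref{lem-diag} we have $\p_s(R_a)-[M_a,R_a]=v_a(R_a)$ with $v_a\in\C((z^{-1}))$. Thus $z$
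is a constant for $\p$ and $\p_t$, and
\[
\p\psi_a=p_a\psi_a,\quad \p_t\psi_a=q_a\psi_a,\quad \p_s\psi_a=q^G_a\psi_a,\quad
\p_sz=v_a(z),
\]
where $p_a=\rho_az+\cdots$, $q_a=z^n+\cdots$ and $q^G_a$ belong to $\K((z^{-1}))$.
Applying the $a$-th column of $U$ to $\psi_a$ we get the {\em formal wave}
\[
\Psi_a=E_a(z)\psi_a,\qquad E_a=e_a+O(z^{-1}),\qquad
\p_t\Psi_a=L\Psi_a,\quad \p_s\Psi_a=M\Psi_a.
\]
One coordinate of $E_a$ is equal to $1$; we call it the distinguished coordinate.

\begin{lem}\label{lem-v}
We have $\deg v_a\le0$, and the coefficients of $z^j$ in $q_a$ and $q_a^G$ are constants
for $j\ge2$.
\end{lem}
\begin{prf}
The commutativity of the three derivations gives $\p q_a=\p_tp_a$ and
\begin{equation}\label{zc}
\p q^G_a=p_{a*}G+v_a\,\p_zp_a,\qquad \p_tq^G_a=q_{a*}G+v_a\,\p_zq_a.
\end{equation}
The assertion on $q_a$ follows. Let $k=\max(1,\deg v_a)$. By the first identity in
\eqref{zc}, the coefficients of $q_a^G$ in degrees greater than $k$ are constants. The
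second one then gives $\deg v_a+n-1\le k$. Hence $k=1$ and $\deg v_a\le0$.
\end{prf}

\begin{dfn}
The coefficients of $p_1,\dots,p_N$ are called the canonical densities. The system is
called S-integrable if their variational derivatives span an infinite dimensional space.
It is called strongly S-integrable if there are linear combinations $c$ of canonical
densities for which the operators $(\delta c/\delta u)_*$ have arbitrarily high order and
invertible leading coefficients.
\end{dfn}

This is the form of the canonical densities used in \cite{CLL,MS}. Up to constant factors
and total derivatives they are the residues of the powers of $R_a$ and its logarithmic
residue \cite{Wi}. Their span does not depend on the choice of $R_a$.

\begin{dfn}
A mode of the branch $a$ is a pair
\[
\al=(\rho_\al,\omega_\al)=(\xi\rho_a,\xi^n)\in\K\oplus\C,\qquad \xi\in\C^*.
\]
The set of all modes is denoted by $\M$. We put $\psi_\al(z)=\psi_a(\xi z)$, define
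$p_\al,q_\al,q_\al^G,E_\al,\Psi_\al$ in the same way, and put $e_\al=e_a$,
$R_\al=R_a/\xi$.
\end{dfn}

A mode determines its branch, because $\lambda_a=\omega_\al\rho_\al^{-n}$. The group
$\C^*$ acts freely on $\M$ by $\xi*\al=(\xi\rho_\al,\xi^n\omega_\al)$, and the orbits
correspond to the branches. For $G\in\Sym_m$ with $m\ge2$, let $\mu_G(\al)\in\C$ be the
coefficient of $z^m$ in $q^G_\al$. We call $\mu_G$ the {\em symbol} of $G$. It satisfies
\begin{equation}\label{symb}
\rho_\al^m\,\frac{\p G}{\p u_m}\,e_\al=\mu_G(\al)\,e_\al,\qquad
\mu_G(\xi*\al)=\xi^m\mu_G(\al),\qquad \mu_F(\al)=\omega_\al.
\end{equation}

\subsection{The main results}

Let $\Phi$ be a root system and $\sigma$ an automorphism of $\Phi$ of order $d$, not
necessarily in the Weyl group. Denote by $\h(\Phi)$ the space of linear functions on the
complex span of $\Phi$, and put
\[
\h_m(\Phi,\sigma)=\{h\in\h(\Phi)\mid h\circ\sigma=e^{2\pi\sqrt{-1}\,m/d}\,h\}.
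\]

\begin{thm}\label{thm-main}
Suppose that the system \eqref{sys} is integrable and that its separant has distinct
nonzero eigenvalues. Then there are irreducible reduced root systems
$\Phi_1,\dots,\Phi_k$, $k\ge0$, automorphisms $\sigma_i$ of $\Phi_i$, and an injective map
$\al\mapsto a(\al)$ from $\bigsqcup_i\Phi_i/\langle\sigma_i\rangle$ to $\{1,\dots,N\}$,
with the following properties.
\begin{itemize}
\item[i)] There are $\rho^{(i)}\in\h_1(\Phi_i,\sigma_i)\otimes\K$ whose values on the
roots are nonzero conserved densities, and for every $G\in\Sym_m$, $m\ge2$, there are
unique $h^{(i)}\in\h_m(\Phi_i,\sigma_i)$, such that
\begin{equation}\label{disp}
\frac{\p G}{\p u_m}\,e_{a(\al)}=\frac{h^{(i)}(\al)}{\rho^{(i)}(\al)^m}\,e_{a(\al)},
\qquad \al\in\Phi_i.
\end{equation}
\item[ii)] There is a space $\mathcal{H}$ of pairwise commuting symmetries such that, for
every $m\ge2$, the map $G\mapsto(h^{(1)},\dots,h^{(k)})$ sends $\mathcal{H}\cap\Sym_m$
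onto $\bigoplus_i\h_m(\Phi_i,\sigma_i)$.
\item[iii)] The system is S-integrable if and only if $k\ge1$.
\item[iv)] If the system is strongly S-integrable, then the map $a$ is bijective and
\[
\Sym_m/\Sym_{m-1}\cong\bigoplus_{i=1}^k\h_m(\Phi_i,\sigma_i),\qquad m\ge2.
\]
\end{itemize}
\end{thm}

\begin{thm}\label{thm-order}
If the system of Theorem \ref{thm-main} is S-integrable, then $\mathcal{H}$ contains a
symmetry of order $2$, $3$ or $5$, unless every $\Phi_i$ is of type $E_8$ and every
$\sigma_i$ has order $30$. In the latter case $N\ge8$ and $\mathcal{H}$ contains a
symmetry of order $7$.
\end{thm}

The proofs will be completed in Section \ref{sec-proof}.

\subsection{Multi-wave solutions and their poles}

Let $\Ser_k$ be the ring of formal sums $\sum_{d\le d_0}f_d$, where
$f_d\in\K(z_1,\dots,z_k)$ is homogeneous of degree $d$. By a divisor we always mean an
irreducible projective hypersurface over $\K$ other than the hyperplanes $z_i=0$. A series
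is {\em regular} along a divisor if all its components are. Otherwise it has a {\em pole},
and its class modulo regular series is its {\em polar part}. The nonzero component of
highest degree of the polar part is called the {\em leading polar part}. A pole is
{\em simple} if it is at most simple in every component.

Take modes $\al_1,\al_2,\al_3$, and write $\psi_i=\psi_{\al_i}(z_i)$,
$p_i=p_{\al_i}(z_i)$, $\rho_i=\rho_{\al_i}$ and so on. Let $\e_i$ be commuting variables
with $\e_i^2=0$. For $J\subset\{1,2,3\}$ denote by $\e_J,\psi_J$ the products, and by
$p_J,q_J$ the sums, over $i\in J$. We look for a solution of \eqref{sys} of the form
\begin{equation}\label{multi}
\hat u=u+\sum_{J\ne\emptyset}\e_JT_J,\qquad T_J=t_J\psi_J,\quad T_i=\Psi_i,
\end{equation}
where $t_J$ is a vector of series in $z_i$, $i\in J$. For $f\in\K$ the value
$\hat f=f(\hat u)$ is defined by Taylor's formula. Denoting the higher Fr\'echet
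derivatives by primes, we get the equations
\begin{align}
(\p_t-L)T_{12}&=F''(\Psi_1,\Psi_2),\label{eq2}\\
(\p_t-L)T_{123}&=F'''(\Psi_1,\Psi_2,\Psi_3)+F''(T_{12},\Psi_3)\notag\\
&\qquad+F''(T_{13},\Psi_2)+F''(T_{23},\Psi_1).\label{eq3}
\end{align}
The operator acting on $t_J$ is $\Lambda_J=\p_t+q_J-L^{p_J}$. For $G\in\Sym_m$, $m\ge2$,
put $\Lambda_J^G=\p_s+q^G_J-M^{p_J}$. By Lemma \ref{lem-v}, $\p_s$ does not raise degrees,
so the part of $\Lambda^G_J$ of degree $m$ is the matrix
\begin{equation}\label{res}
g^G_J=\sum_{i\in J}\mu_G(\al_i)z_i^m-\Big(\sum_{i\in J}\rho_iz_i\Big)^m\frac{\p G}{\p u_m}.
\end{equation}
All these matrices are diagonal in the basis $e_a$. The matrix $g_J=g_J^F$ is invertible
for $|J|\ge2$. Hence $\Lambda_J$ is invertible, and the solution \eqref{multi} exists and
is unique. We also write $t_{\al\be}(z_1,z_2)$ and $t_{\al\be\gamma}(z_1,z_2,z_3)$ for
$t_{12}$ and $t_{123}$. By uniqueness these series are invariant under simultaneous
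permutations of modes and variables, and replacing $\al_i$ by $\xi*\al_i$ amounts to
replacing $z_i$ by $\xi z_i$.

\begin{lem}\label{lem-G}
For every symmetry $G$ we have $\p_s\hat u=G(\hat u)$.
\end{lem}
\begin{prf}
The difference $W=\p_s\hat u-G(\hat u)$ satisfies $\p_tW=F_*(\hat u)W$, and its
coefficients at $\e_J$ vanish for $|J|\le1$. A nonzero coefficient with minimal $J$ would
give an element of the kernel of $\Lambda_J$.
\end{prf}

\begin{dfn}
Two modes $\al,\be$ are said to interact if $t_{\al\be}$ has a pole along $z_1=z_2$.
\end{dfn}

\begin{lem}\label{lem-poles}
i) The series $t_{\al\be}$ has finitely many polar divisors, all of the form
$z_2=\xi z_1$ with $\xi\in\C^*$. If $\al,\be$ interact, then $\al+\be\in\M\cup\{0\}$, and
every symbol satisfies
\[
\mu_G(\al)+\mu_G(\be)=\mu_G(\al+\be),\qquad\mbox{where }\mu_G(0)=0.
\]
If moreover $\al+\be\ne0$, the leading polar part has the form
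\begin{equation}\label{amp}
f\,\frac{z_1^{\ell+r}}{(z_2-z_1)^r}\,e_{\al+\be}+\mbox{poles of lower order},\qquad
f\in\K^*,\ \ell\in\Z,\ r\ge1.
\end{equation}

ii) A polar divisor of $t_{123}$ is either polar for one of the $t_{ij}$, or is a line
$z_j=\xi z_i$ with $\xi\in\C^*$ and $\al_i+\xi*\al_j=0$.
\end{lem}
\begin{prf}
Let $C$ be polar for $t_J$ but not for any $t_{J'}$ with $J'\subsetneq J$. By Lemma
\ref{lem-G} the polar part of $t_J$ is annihilated by all $\Lambda^G_J$. So the most
singular coefficient of the leading polar part is annihilated by all $g_J^G|_C$. Suppose
that $e_a$ occurs in this coefficient. Let $\al_0=(\rho_a,1)$ and
$z_0=\sum_{i\in J}\rho_iz_i/\rho_{\al_0}$. Then for all $G\in\Sym_m$, $m\ge2$,
\begin{equation}\label{fermat}
\sum_{i\in J}\mu_G(\al_i)z_i^m=\mu_G(\al_0)z_0^m\qquad\mbox{on }C.
\end{equation}
We replace $C$ by one of its components over the algebraic closure of $\K$.

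Let $J=\{1,2\}$. The equations \eqref{fermat} for $F$ and for a non-degenerate symmetry of
order $m>n$ define two distinct smooth curves over $\C$ in the plane $(z_0:z_1:z_2)$. They
have finitely many common points, all defined over $\C$. Thus $z_2=\xi z_1$ and
$z_0=\xi'z_1$ on $C$, with $\xi,\xi'\in\C$. When $\xi=1$ we get
$\al+\be=(\xi'\rho_a,\xi'^n)$. If this is not zero, it is a mode and it determines $a$.
This proves i).

Let $J=\{1,2,3\}$, and use non-degenerate symmetries. The function $z_0$ is not zero on
$C$, since a smooth curve of degree $m\ge2$ contains no line. Note that pairwise
non-proportional nonzero functions $f_i$ on $C$ have linearly independent $m$-th powers
for large $m$. Indeed, the Wronskian of these powers divided by $\prod f_i^m$ is a
polynomial in $m$, and its leading coefficient is the Vandermonde determinant of the
logarithmic derivatives of the $f_i$. So \eqref{fermat} implies that each of
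$z_0,\dots,z_3$ is proportional on $C$ to another one. They are not all proportional, as
$C$ is a curve. Hence $C$ is a line $z_j=\xi z_i$ on which $z_0$ is proportional to the
third variable. This gives $\rho_i+\xi\rho_j=0$, and then \eqref{fermat} with $G=F$ gives
$\omega_i+\xi^n\omega_j=0$. In particular $\xi\in\C^*$. The lemma is proved.
\end{prf}

\subsection{Two expansions}

Write $w=z_3$. We shall expand the components of $t_J$ for large $w$ and for small $w$.
Let $I=\{3\}$ in the first case and $I=\{1,2\}$ in the second, and call the degree of a
rational function in the variables $z_i$, $i\in I$, its $I$-degree.

The $I$-degrees of the components of $t_J$ are bounded above. Indeed, let $k=n$, $n-1$ or
$0$ according as $|I\cap J|=2$, $1$ or $0$. The coefficients of $\Lambda_J-g_J$ have
$I$-degree at most $k$, and $g_J^{-1}$ has $I$-degree at most $-k$. So the geometric series
for $\Lambda_J^{-1}$ does not raise $I$-degrees.

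Therefore the expansion for large $w$ lies in $\Ser_2((w^{-1}))$. The expansion for small
$w$ lies in the ring of sums $\sum_{k\le k_0}f_k$, where $f_k$ is a Laurent series in
$w^{-1}$ whose coefficients are homogeneous of degree $k$ in $z_1,z_2$. Both expansions
are injective homomorphisms commuting with $\p$ and $\p_t$.

For $|J|\ge2$ the operator $\Lambda_J$ remains injective over both rings. If
$|I\cap J|\ne1$, its leading term is $g_{12}$. If $I\cap J=\{i\}$, we conjugate it by $U$.
The leading term in $z_i$ of its $a$-th diagonal entry is
$(\omega_i-\lambda_a\rho_i^n)z_i^n$ when $a$ is not the branch of $\al_i$. Otherwise it is
$-n\omega_i\rho_i^{-1}z_i^{n-1}(\p+p_{J\setminus i})$, which is also injective.

\begin{lem}\label{lem-exp}
i) Let $\hat u$ be the solution \eqref{multi} with $\e_3=0$, and put
$\phi=\p^{-1}(\hat p_3-p_3)$, computed coefficientwise in $w$. Then
$\p_t\phi=\hat q_3-q_3$, and for large $w$
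\begin{equation}\label{large}
\Psi_3+\e_1T_{13}+\e_2T_{23}+\e_1\e_2T_{123}=\hat E_3\,e^{\phi}\,\psi_3.
\end{equation}
ii) For small $w$,
\begin{equation}\label{small}
t_{123}\,\psi_3=t_{12*}\Psi_3+t_{12}\,\p^{-1}\big((p_1+p_2)_*\Psi_3\big).
\end{equation}
\end{lem}
\begin{prf}
The operator $\p$ is invertible on multiples of $\psi_J$, $J\ne\emptyset$, so $\phi$ is
well defined. The substitution $f\mapsto\hat f$ commutes with $\p$ and $\p_t$. Applying it
to $\p_tp_3=\p q_3$ we get the formula for $\p_t\phi$. Applying it to
$(\p_t+q_3-L^{p_3})E_3=0$ we see that the right hand side of \eqref{large} solves the
system linearized at $\hat u$. So does the left hand side, and the two agree at
$\e_1=\e_2=0$. By the injectivity of the $\Lambda_J$ they are equal.

For ii) take $\hat u=u+\e_3\Psi_3$ and $\hat\psi_i=\exp(\p^{-1}(\hat p_i-p_i))\psi_i$ for
$i=1,2$. For the same reason
\[
\hat u+\e_1\hat E_1\hat\psi_1+\e_2\hat E_2\hat\psi_2+\e_1\e_2\hat t_{12}\hat\psi_1\hat\psi_2
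\]
solves \eqref{sys}, and hence is the expansion of \eqref{multi}. Its coefficient at
$\e_1\e_2\e_3$ gives \eqref{small}.
\end{prf}

\section{Structure flows}

\subsection{The resonance of opposite modes}

Put $\Delta=z_1-z_2$. We are still free to replace $R_a$ by $f(R_a)$, where
$f=z+O(1)\in\C((z^{-1}))$. This acts on the $t_J$ by a substitution in the variables $z_i$,
and changes neither their polar divisors nor their leading polar parts.

\begin{lem}\label{lem-simple}
The operators $R_a$ can be chosen so that, whenever $\al$ and $-\al$ are modes, the series
$t_{\al,-\al}$ and $t_{\al,-\al,\be}$ have at most simple poles along $\Delta=0$. If the
first series is regular there, so is the second.
\end{lem}
\begin{prf}
Suppose that $t_{\al,-\al}$ has a nonzero polar part $t^-$, and let $G$ be a
non-degenerate symmetry of order $m>2$. By Lemmas \ref{lem-v} and \ref{lem-poles},
$q^G_{\pm\al}=\pi_\pm(z)+O(z)$, where $\pi_\pm\in\C[z]$ have degree $m$ and opposite
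leading coefficients. Let $\varphi_G=z+O(1)\in\C((z^{-1}))$ solve
$\pi_+(z)+\pi_-(\varphi_G(z))=0$. Division with remainder in the coefficients gives
\[
\Lambda^G_{12}=\Lambda'+\Lambda''\cdot(z_2-\varphi_G(z_1)),
\]
where $\Lambda'$ is obtained from $\Lambda_{12}^G$ by setting $z_2=\varphi_G(z_1)$ in
$p_2$ and $q_2^G$. Since $p_\al(z)+p_{-\al}(\varphi_G(z))=O(1)$, the operator $\Lambda'$
raises degrees by at most $1$. The operator $\Lambda''$ has regular coefficients, and its
leading term restricts on $\Delta=0$ to the scalar $m\mu_G(-\al)z_1^{m-1}$. So it is
invertible on polar parts, and $\Lambda_{12}^Gt^-=0$ implies
\[
\deg\big((z_2-\varphi_G(z_1))\,t^-\big)\le\deg t^-+2-m.
\]
Comparing these inequalities for different $G$, we see that the $\varphi_G$ converge to a
series $\varphi$ as $m\to\infty$, and that $(z_2-\varphi(z_1))t^-=0$.

If $\al$ and $-\al$ belong to different branches, we change the parameter of the second
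branch so that $\varphi(z)=z$. Otherwise $-\al=(-1)*\al$. By symmetry, the polar part of
$t_{\al\al}$ along $z_1+z_2=0$ is then annihilated by both $z_2+\varphi(z_1)$ and
$z_1+\varphi(z_2)$, and we take $(z+\varphi(z))/2$ as the new parameter. Each branch has at
most one opposite branch, so these choices are compatible.

Finally, by Lemma \ref{lem-poles} the denominators of $t_{\al,-\al,\be}$ vanish near the
point $(1:1:0)$ only on $\Delta=0$ and $w=0$. So the order of the pole along $\Delta=0$ can
be read off from the expansion \eqref{small}.
\end{prf}

We fix such a choice of the $R_a$. By Lemmas \ref{lem-poles} and \ref{lem-simple}, every
polar divisor of $t_{123}$ is polar for one of the $t_{ij}$. For a pair of opposite modes
$\pm\al$ define the residues
\[
\kappa(z)=\Delta\,t_{\al,-\al}\big|_{z_1=z_2=z},\qquad
\kappa_\be(z,w)=\Delta\,t_{\al,-\al,\be}\big|_{z_1=z_2=z},
\]
and let $\kappa_\be^\circ$ be the coordinate of $\kappa_\be$ that is distinguished for
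$E_\be$. The poles of $\kappa_\be$ lie on finitely many divisors $w=\xi z$, $\xi\in\C^*$.
Put
\[
P=p_\al(z)+p_{-\al}(z)=O(1),\qquad Q=q_\al(z)+q_{-\al}(z).
\]

\begin{lem}\label{lem-kappa}
The components of $\kappa_\be$ are $O(w)$ as $w\to\infty$, and
\begin{gather}
\kappa_\be=\kappa^\circ_\be\,E_\be(w)+(E_\be(w)_*)^P\kappa,\label{k1}\\
(\p+P)\kappa_\be^\circ=(p_\be(w)_*)^P\kappa,\qquad
(\p_t+Q)\kappa_\be^\circ=(q_\be(w)_*)^P\kappa.\label{k2}
\end{gather}
The three terms containing $\kappa$ have no poles. For small $w$ we have
\begin{equation}\label{k3}
\kappa_\be\,\psi_\be=\kappa_*\Psi_\be+\kappa\,\p^{-1}(P_*\Psi_\be).
\end{equation}
\end{lem}
\begin{prf}
By the description of the polar divisors, taking the residue commutes with both
expansions. Thus \eqref{k3} follows from \eqref{small}. In \eqref{large}, only the
coefficients of $\e_1\e_2$ in $\phi$ and in $\hat E_3$ can have a pole along $\Delta=0$.
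Taking residues in Lemma \ref{lem-exp} i) we obtain the bound $O(w)$, and the identities
\eqref{k1}, \eqref{k2} for large $w$. The terms containing $\kappa$ have degree at most
$\deg\kappa$ in $z$ and at most $1$ in $w$. So their homogeneous components are Laurent
polynomials, and the identities hold in $\Ser_2$.
\end{prf}

\subsection{The structure flow of an active mode}

\begin{dfn}
A mode $\al$ is called active if $-\al\in\M$ and one of the series $\kappa_\be$ has a pole.
\end{dfn}

This property depends only on the branch of $\al$. By Lemma \ref{lem-simple}, an active
mode $\al$ interacts with $-\al$.

\begin{prp}\label{prp-flow}
Let $\al$ be active. There is a series $H\in\K((z^{-1}))$ of degree zero such that
$\p H=PH$ and $\p_tH=QH$. The coefficients of $K(z)=H\kappa$ are symmetries, and for small
$w$
\begin{equation}\label{Kstar}
K(z)_*\Psi_\be(w)=H\kappa_\be\,\psi_\be(w).
\end{equation}
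The symmetries obtained in this way from all active modes commute with each other.
\end{prp}
\begin{prf}
By \eqref{k1}, some $\kappa^\circ_\be$ has a pole along a divisor $w=\xi z$. Let $\chi(z)$
be a nonzero coefficient of a negative power of $w-\xi z$ in its expansion at fixed $z$. By
\eqref{k2} we have $(\p+P)\chi=(\p_t+Q)\chi=0$, and we put $H=z^{\deg\chi}/\chi$. The
residue of \eqref{eq2} is $(\p_t+Q-L^P)\kappa=0$, which means that $\p_tK=LK$. The formula
\eqref{Kstar} follows from \eqref{k3} and the identity $P_*=\p\circ H^{-1}H_*$.

Let $G$ be a coefficient of $K$. The distinguished coordinate of \eqref{Kstar} shows that
$q_\be^G(w)$ is the corresponding coefficient of $H\kappa_\be^\circ$. By \eqref{k2},
$\p q^G_\be=p_{\be*}G$. Comparing with \eqref{zc} we find that $v_a=0$ for all $a$. So $z$
and $w$ are constants for $\p_s$. In view of Lemma \ref{lem-G}, the proof of the second
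identity in \eqref{k2} and the first paragraph of this proof now apply with $\p_s,q^G,M$ in
place of $\p_t,q,L$. They give $\p_sK'=MK'$ for the series $K'$ of any active mode.
\end{prf}

\begin{rmk}
Identify $\psi_\al(z)\psi_{-\al}(z)$ with $H$. Then
$\psi_\al(z+\Delta)\psi_{-\al}(z)=H(1+\Delta\zeta+\cdots)$, where $\zeta$ is given by the
reciprocal transformation
\[
d\zeta=\p_zp_\al\,dx+\p_zq_\al\,dt.
\]
Hence $T_{12}=\Delta^{-1}K+(T_0+\zeta K)+O(\Delta)$ with a local $T_0$. The finite part is
the quasi-local solution \eqref{ql} of \eqref{eq2}, and $\p_tK=LK$ is the coefficient of
$\zeta$ in that equation. This is the mechanism by which the structure flow of a Jacobi
structure is a symmetry in \cite{LZ}, and we call $K$ the structure flow of $\al$.
\end{rmk}

\subsection{Conservation laws and active modes}

\begin{prp}\label{prp-S}
The system is S-integrable if and only if it has an active mode. If it is strongly
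S-integrable, then all modes are active.
\end{prp}

We first need a lemma.

\begin{lem}\label{lem-fin}
For each $l$, the variational derivatives of conserved densities that have order at most
$l$ span a finite dimensional space.
\end{lem}
\begin{prf}
We may assume $l\ge2n$. Such a variational derivative $y$ satisfies $\p_ty+L^\dagger y=0$,
where $L^\dagger$ is the formal adjoint of $L$. This equation is polynomial in the $u_j$
with $j>l$. Giving them constant values, we obtain a linear system of PDEs in
$x,u,\dots,u_l$ with holomorphic coefficients. Let $\xi,\eta_0,\dots,\eta_l$ be the dual
variables. The principal symbols of the equations are
$(-\xi-\sum_{j\le l}u_{j+1}\cdot\eta_j)^nA^T$, with $u_{l+1}$ arbitrary. So $\eta_l$ and
$\xi+\sum_{j<l}u_{j+1}\cdot\eta_j$ vanish on the characteristic variety. The ideal of the
characteristic variety of a coherent $\mathcal{D}$-module is closed under the Poisson
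bracket \cite{Ga}. Hence $\eta_{l-1},\dots,\eta_0$ and $\xi$ also vanish on it. The system
is therefore equivalent to a flat connection of finite rank, and the lemma follows.
\end{prf}

\begin{prfn}{Proposition \ref{prp-S}}
Let $c$ be a linear combination of canonical densities and $y=\delta c/\delta u$. Take two
modes $\al_1,\al_2$, and let $c_{12}$ be the coefficient of $\e_1\e_2$ in $\hat c$.
Integration by parts gives
\begin{equation}\label{parts}
\p^{-1}c_{12}=Y+BT_{12}+B'(\Psi_1,\Psi_2),\qquad
Y=\p^{-1}\big(\Psi_2\cdot y_*\Psi_1+y\cdot T_{12}\big),
\end{equation}
where $B$ is a differential and $B'$ a bidifferential operator over $\K$. Below we omit the
common factor $\psi_1\psi_2$. Let $y_*=S\p^l+\cdots$. Then
$\deg Y\le\max(l,\deg t_{12})-1$. If $l>\deg t_{12}$, the component of $Y$ of degree $l-1$
is
\begin{equation}\label{Ytop}
(e_{\al_2}\cdot Se_{\al_1})\,\frac{(\rho_1z_1)^l}{\rho_1z_1+\rho_2z_2}.
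\end{equation}

Suppose that $l>1+\deg t_{\al\be}$ for all $\al,\be$; there are only finitely many such
degrees. We claim that every mode $\al_1$ with $Se_{\al_1}\ne0$ is active. Choose $\al_2$
so that \eqref{Ytop} is not zero. By the distinguished coordinate of \eqref{large}, every
polar divisor of $\p^{-1}c_{12}$ is polar for some $t_{\al_1\al_2\be}$, and hence for
$t_{12}$. So \eqref{parts} shows that $\rho_1z_1+\rho_2z_2=0$ is polar for $t_{12}$. By
Lemma \ref{lem-poles} we may rescale $\al_2$ so that $\al_2=-\al_1$. The residue of
$\p^{-1}c_{12}$ is then a linear combination of coefficients of the series
$\kappa_\be^\circ$, expanded for large $w$. If $\al_1$ were not active, the two expansions
of $\kappa^\circ_\be$ would coincide, and by \eqref{k3} these coefficients would have degree
at most $\deg\kappa$. The same bound holds for the residue $B^P\kappa$ of $BT_{12}$. But the
residue of $Y$ has degree $l>\deg\kappa$. This proves the claim. Together with Lemma
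\ref{lem-fin}, it gives the existence of an active mode and the last assertion.

Conversely, suppose that the system is not S-integrable, so that the orders $l$ are
bounded. By \eqref{parts}, the coefficients of $\kappa_\be^\circ$ for large $w$ have
bounded degree in $z$. Each homogeneous component then has a finite expansion, and so is a
Laurent polynomial. By \eqref{k1} no mode is active.
\end{prfn}

\section{Root systems}

\subsection{Factorization of the three-wave solution}

We fix an active mode $\al$. A pair of modes $(\be,\be+\al)$ is called a {\em link} if
$\al$ interacts with $\be$ and $-\al$ interacts with $\be+\al$. By Lemma \ref{lem-poles}
there are finitely many links. Let $(f,\ell,r)$ and $(f',\ell',r')$ be the data \eqref{amp}
of $t_{\al,\be}$ and $t_{-\al,\be+\al}$. We call $\ell+\ell'+1$ the {\em degree},
$r+r'$ the {\em order}, and $X=ff'$ the {\em coefficient} of the link.

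Denote by $t^{[k]}_\be$ the component of degree $k-1$ of $t_{\al,-\al,\be}$. Its residue is
the component of degree $k$ of $\kappa_\be$. The only polar lines that can pass through the
point $(1:1:1)$ are
\[
\Delta=0,\qquad y_1:=z_3-z_1=0,\qquad y_2:=z_3-z_2=0.
\]
We write the polar part along $y_i=0$ as $\sum_{j\ge1}a_j(z_1,z_2)\,y_i^{-j}$, and refer to
the $a_j$ as its coefficients.

\begin{lem}\label{lem-fact}
Let $\be\ne-\al$, and consider the polar part of $t_\be^{[k]}$ along $y_1=0$.
\begin{itemize}
\item[i)] If $(\be,\be+\al)$ is not a link, or is a link of degree less than $k$, then all
its coefficients are regular at $\Delta=0$.
\item[ii)] If $(\be,\be+\al)$ is a link of degree $k$ and order $s$, then $a_1$ has a pole
of order exactly $s-1$ at $\Delta=0$. When $s=2$, the polar part equals
$Xz_1^{k+1}e_\be/(y_1\Delta)$ up to terms with regular coefficients.
\end{itemize}
For $\be\ne\al$ the same holds along $y_2=0$, with the link $(\be-\al,\be)$ and with
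$-X$, $y_2$ in place of $X$, $y_1$.
\end{lem}
\begin{prf}
If $\al$ and $\be$ do not interact, there is no pole along $y_1=0$. Otherwise
$\gamma=\al+\be$ is a mode; let $a$ be its branch. Consider the module of polar parts along
$y_1=0$, multiplied by $\psi_1\psi_3$. On this module $\p$ has the invertible leading term
$\rho_\gamma z_1+\rho_\be y_1$, so pseudo-differential operators act on it. The polar part
$T^-$ of $T_{13}$ satisfies $\p_tT^-=LT^-$. For $b\ne a$ the leading term of $\p_t-L_b$ is
invertible. Hence $U^{-1}T^-$ has only its $a$-th coordinate $\tau$ different from zero,
and $\p_t\tau=L_a\tau$. The leading polar part of $\tau$ is
$fz_1^{\ell+r}y_1^{-r}+\cdots$.

The operator $R_\gamma-z_1$ has leading term $\theta y_1$, where
$\theta=\rho_\be/\rho_\gamma\ne0$. For a homogeneous $g\in\C(z_2,y)$ put
\begin{equation}\label{taylor}
g(z_2,R_\gamma)=\sum_{j\ge0}\frac1{j!}\,\p_y^jg(z_2,z_1)\,(R_\gamma-z_1)^j.
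\end{equation}
Multiplication by $y_1$ is nilpotent on each component of a polar part, so only finitely
many terms contribute to each degree. The assignment \eqref{taylor} is multiplicative and
sends $y$ to $R_\gamma$. We extend it to series with components in $\K\otimes\C(z_2,y)$,
placing the elements of $\K$ on the left. Since $R_\gamma$ commutes with $\p_t-L_a$, and
since $\p=p_\gamma(R_\gamma)$ and $L_a=q_\gamma(R_\gamma)$, the map
\[
g(z_2,y)\,\psi_\gamma(y)\longmapsto g(z_2,R_\gamma)\,\tau
\]
commutes with $\p$ and $\p_t$. It sends $\Psi_\gamma(y)$ to $T^-$. Applying it to the
equation \eqref{eq2} for the modes $-\al,\gamma$, we find that
\begin{equation}\label{fact}
W=\psi_2\;t_{-\al,\gamma}(z_2,R_\gamma)\,\tau
\end{equation}
satisfies $(\p_t-L)W=F''(T^-,\Psi_2)$. By \eqref{eq3}, the polar part of $T_{123}$ satisfies
the same equation. The restriction of $g_{123}$ to $y_1=0$ is the matrix $g_{12}$ of the
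modes $\gamma,-\al$, which is invertible. So the polar part of $T_{123}$ is $W$.

The coefficients of $(R_\gamma-z_1)^j\tau$ do not depend on $z_2$. Poles at $\Delta=0$
therefore arise in \eqref{fact} only from those components of $t_{-\al,\gamma}$ that are
singular on the diagonal. These exist only in the case of a link, and they contribute only
to degrees at most $\ell+\ell'$. This proves i). In degree $\ell+\ell'$ their contribution
is the polar part of the expansion in $y_1$ of
\[
\Big(\frac{fz_1^{\ell+r}}{y_1^r}+\cdots\Big)
\Big(\frac{f'z_2^{\ell'+r'}}{(\Delta+\theta y_1)^{r'}}\,e_\be+\cdots\Big),
\]
where the dots denote terms that are less singular. The most singular term of the
coefficient of $y_1^{-1}$ is a nonzero multiple of
$\binom{-r'}{r-1}\theta^{r-1}\Delta^{1-s}$. This proves ii). The last assertion follows by
exchanging the first two waves, which changes the sign of $\Delta$.
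\end{prf}

Let $\nu$ be the largest degree in which one of the series $\kappa_\be$ has a pole. Let
$X_\be$ be the coefficient of $(\be,\be+\al)$ if this is a link of degree $\nu$, and let
$X_\be=0$ otherwise. Denote by $H_0$ the leading coefficient of $H$.

\begin{lem}\label{lem-c}
No link of degree $\nu$ contains $\al$ or $-\al$. There is a nonzero function
$c:\M\to\C$ with finite support such that, near $w=z$, the component of degree $\nu$ of
$H\kappa_\be$ is
\[
\frac{c(\be)\,z^{\nu}}{1-w/z}\,e_\be+\mbox{regular terms}.
\]
For $\be\ne\pm\al$ it satisfies
\begin{equation}\label{string}
c(\be)=H_0\,(X_{\be-\al}-X_\be).
\end{equation}
\end{lem}
\begin{prf}
We start with a local observation. Suppose that the coefficients of one of the two polar
parts of $t^{[k]}_\be$, along $y_1=0$ or $y_2=0$, have at most simple poles at $\Delta=0$.
After subtracting this polar part, we have near $(1:1:1)$ a function with poles only along
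the other line and along $\Delta=0$, the latter being simple. So the coefficients of the
other polar part also have at most simple poles. After subtracting both polar parts, the
residue along $\Delta=0$ is regular at $w=z$.

Suppose that there are links, and let $k$ be their largest degree. The links of degree $k$
form finite maximal chains $\be,\be+\al,\dots,\be+l\al$. Since $0\notin\M$, the mode $\al$
can only be the first element of a chain, $-\al$ can only be the last, and they do not lie
in the same chain. So each chain has an end different from $\pm\al$. At this end one of the
two polar parts has regular coefficients, by Lemma \ref{lem-fact} i). By the observation
and Lemma \ref{lem-fact} ii), the adjacent link has order $2$ and the residue has a pole at
$w=z$. Thus $k\le\nu$. Moving along the chain and using the observation at each interior
element, we find that all its links have order $2$.

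The series $t_{\al\al}$ and $t_{-\al,-\al}$ are symmetric, so the exponent $r$ in
\eqref{amp} is even for them. Hence a link containing $\al$ or $-\al$ has order at least
$3$, and its degree is less than $k$. This proves the first assertion.

We now consider $t_\be^{[\nu]}$, whether or not there are links. If $\be\ne\pm\al$, Lemma
\ref{lem-fact} and the observation show that its residue is
$(X_\be-X_{\be-\al})z^{\nu+1}e_\be/(w-z)$ up to regular terms. If $\be=\al$, the polar part
along $y_1=0$ has regular coefficients. After subtracting it, only simple poles along
$\Delta=0$ and $y_2=0$ remain, by Lemma \ref{lem-simple}. So the residue has at most a simple
pole at $w=z$, whose coefficient is proportional to $e_\be$ by \eqref{k1}. The case
$\be=-\al$ is similar.

The values $c(\be)$ are constants, since by \eqref{k2} the polar part of
$H\kappa_\be^\circ$ is annihilated by $\p$. Finally,
$\kappa_{\xi*\be}(z,w)=\kappa_\be(z,\xi w)$. So $c$ has finite support, and it is nonzero by
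the choice of $\nu$.
\end{prf}

\subsection{Reflections}

Let $\V$ be the complex vector space generated by symbols $[\be]$, $\be\in\M$, subject to
the relations $[\be]+[\gamma]=[\be+\gamma]$ for all interacting pairs, where $[0]=0$. By
Lemma \ref{lem-poles}, the functions $\be\mapsto\rho_\be$ and $\mu_G$, in particular
$\be\mapsto\omega_\be$, extend linearly to $\V$. So $\M$ embeds in $\V\setminus\{0\}$, and
we omit the brackets. The action of $\C^*$ on $\M$ extends to a linear action on $\V$.

\begin{dfn}
A coroot of a mode $\al$ is a linear function $\al^\vee$ on $\V$, with $\al^\vee(\al)=2$,
whose restriction to $\M$ is integer valued and has finite support, and for which the
reflection $s_\al(\be)=\be-\al^\vee(\be)\al$ preserves $\M$.
\end{dfn}

\begin{prp}\label{prp-coroot}
Let $\al$ be active. Then $\al$ has a coroot, and the vector $2\al\in\V$ is not a mode. For
each $m\ge2$, a constant multiple of a coefficient of the structure flow of $\al$ belongs
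to $\Sym_m$ and has the symbol
\begin{equation}\label{proj}
\be\longmapsto\sum_{\xi\in\C^*}\xi^{-m}\,\al^\vee(\xi*\be).
\end{equation}
\end{prp}
\begin{prf}
By Lemmas \ref{lem-kappa} and \ref{lem-c}, the components of $H\kappa_\be$ of degree
greater than $\nu$ are Laurent polynomials of degree at most $1$ in $w$. Up to such a
Laurent polynomial, the component of degree $\nu$ is
\[
z^\nu\sum_{\xi\in\C^*}\frac{c(\xi*\be)}{1-w/(\xi z)}\,e_\be.
\]
Let $K_m$ be the coefficient of $z^{\nu-m}$ in $K$, where $m\ge2$. By \eqref{Kstar},
\[
K_{m*}\Psi_\be(w)=\Big(w^m\sum_\xi\xi^{-m}c(\xi*\be)\,e_\be+O(w^{m-1})\Big)\psi_\be(w).
\]
The vectors $e_a$ form a basis, so $K_m\in\Sym_m$, and its symbol is
$\sum_\xi\xi^{-m}c(\xi*\be)$. These symbols respect the relations of $\V$ for all $m\ge2$.
The sequences $(\xi^{-m})_{m\ge2}$ are linearly independent, so $c$ itself extends linearly
to $\V$.

The links of degree $\nu$ divide $\M\setminus\{\pm\al\}$ into maximal chains
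$\be,\be+\al,\dots,\be+l\al$, where we now allow $l=0$. By \eqref{string}, the sum of $c$
over a chain is zero. By linearity,
\[
c(\be+j\al)=(j-l/2)\,c(\al),\qquad 0\le j\le l.
\]
Also $c(-\al)=-c(\al)$. Since $c\ne0$, it follows that $c(\al)\ne0$. Put
$\al^\vee=2c/c(\al)$. This function is integer valued on $\M$, and $s_\al$ reverses each
chain and exchanges $\pm\al$. If $2\al$ were a mode, its position in its chain would satisfy
$2j-l=4$. Then $j\ge4$, and the chain would contain $0$, which is impossible.
\end{prf}

\subsection{Proofs of the main theorems}\label{sec-proof}

Let $\Phi\subset\M$ be the orbit of the set of active modes under the group generated by
their reflections. Each element of $\Phi$ has a coroot, obtained by transport from an
active mode.

\begin{lem}\label{lem-root}
Coroots are unique. The relation $\al^\vee(\be)\ne0$ on $\Phi$ is symmetric, and the
connected components of the resulting graph are finite irreducible reduced root systems.
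\end{lem}
\begin{prf}
If $\al$ has a coroot, a set of the form $\be+\Z\al$ contains only finitely many modes,
because $\al^\vee$ has finite support. Two different coroots of $\al$ differ on some mode
$\be$. The product of their reflections translates $\be+\Z\al$ by a nonzero multiple of
$\al$, which is a contradiction. Similarly, if $\al^\vee(\be)=j\ne0$ and
$\be^\vee(\al)=0$, then $(s_\al s_\be)^2$ fixes $\al$ and sends $\be$ to $\be-2j\al$, which
is again impossible.

Each reflection $s_\al$ preserves each component: if it moves $\be$, then both $\be$ and
$s_\al\be$ are adjacent to $\al$. If $\be_0,\be_1,\be_2,\be_3$ were a shortest path, then
$s_{\be_1}\be_2$ would be adjacent to both $\be_0$ and $\be_3$. So each component has
diameter at most $2$. Every vertex has finitely many neighbours, hence the component is
finite. It thus satisfies the axioms of a root system in its linear span
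\cite[Ch.~VI, \S1]{Bo}. It is irreducible because it is connected, and it is reduced by
Proposition \ref{prp-coroot}.
\end{prf}

\begin{prfn}{Theorem \ref{thm-main}}
The group $\C^*$ preserves the set of active modes. By the uniqueness of coroots it
preserves $\Phi$ and permutes its components. There are at most $N$ orbits of components;
let $\Phi_1,\dots,\Phi_k$ represent them. The stabilizer of $\Phi_i$ acts freely on this
finite set, so it is the group of roots of unity of some order $d_i$. Let $\sigma_i$ be the
action of $\eta_i=e^{2\pi\sqrt{-1}/d_i}$, and let $a(\al)$ be the branch of $\al$. Two
elements of $\bigsqcup\Phi_i$ have the same branch if and only if they lie in one orbit of
some $\sigma_i$.

Let $\rho^{(i)}$ and $h^{(i)}$ be the restrictions of $\be\mapsto\rho_\be$ and of $\mu_G$ to
the span of $\Phi_i$. The function $\rho_\be$ is the leading coefficient of $p_\be$, so it
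is a conserved density. Now i) is a restatement of \eqref{symb}.

Let $\mathcal{H}$ be the span of the coefficients of all structure flows. It is commutative
by Proposition \ref{prp-flow}. For an active $\al\in\Phi_i$, the symbol \eqref{proj}
vanishes on $\Phi_j$ when $j\ne i$, and its restriction to $\Phi_i$ is
\[
\sum_{l=0}^{d_i-1}\eta_i^{-lm}\,\al^\vee\circ\sigma_i^l.
\]
This is $d_i$ times the projection of $\al^\vee$ onto $\h_m(\Phi_i,\sigma_i)$. Every root of
$\Phi_i$ is obtained from an active one by reflections in active roots of $\Phi_i$. So the
coroots of the active roots span $\h(\Phi_i)$, and ii) follows.

The assertion iii) and the first part of iv) follow from Proposition \ref{prp-S}. When $a$
is bijective, the vectors $h^{(i)}$ determine $\p G/\p u_m$, and ii) gives the stated
isomorphism. The theorem is proved.
\end{prfn}

\begin{prfn}{Theorem \ref{thm-order}}
Fix one of the pairs $(\Phi_i,\sigma_i)$, and write $d=d_i$ and
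$\h_m=\h_m(\Phi_i,\sigma_i)$. By Theorem \ref{thm-main} ii), $\mathcal{H}$ contains a
symmetry of order $m\ge2$ whenever $\h_m\ne0$. By part i), no root vanishes identically on
$\h_1$, so $\h_1$ contains a vector $h$ on which no root vanishes. Since $\sigma_i$
preserves the root lattice, its characteristic polynomial is divisible by the $d$-th
cyclotomic polynomial. Thus $\h_m\ne0$ for every $m$ prime to $d$, and the rank of
$\Phi_i$ is at least the value $\varphi(d)$ of Euler's function.

If $30$ does not divide $d$, one of the numbers $2,3,5$ is prime to $d$. Suppose that $30$
divides $d$. Then the rank is at least $8$, so $\Phi_i$ is classical or of type $E_8$. In
the classical case all automorphisms are signed permutations of the standard coordinates
$x_j$, and preserve the polynomial $\sum x_j^4$. Its gradient at $h$ therefore lies in
$\h_3$. In types $B$, $C$, $D$ this gradient is clearly nonzero. In type $A$ it vanishes
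only if all $x_j^3$ are equal, which is impossible for more than three distinct numbers. So
$\h_3\ne0$.

In type $E_8$ the inequality $\varphi(d)\le8$ forces $d=30$. Then $\h_7\ne0$, and
$\sigma_i$ has $240/30=8$ orbits, so that $N\ge8$.
\end{prfn}

\section{Examples}

\subsection{The Sawada--Kotera equation}

The construction can be followed by hand for the equation
\[
u_t=u_5+5uu_3+5u_1u_2+5u^2u_1
\]
on the background $u=0$, where $\Psi=e^{zx+z^5t}$. For $\al=(1,1)$ the equations
\eqref{eq2} and \eqref{eq3} give
\begin{gather*}
t_{\al\al}=\frac1{z_1^2+z_1z_2+z_2^2}-\frac1{z_1z_2},\\
\kappa_\al=\frac{2w(z^4+w^4)}{z^2(z^6-w^6)}
=\frac1{3z^3}\sum_{\xi^6=1}\frac{\xi+\xi^{-1}}{1-w/(\xi z)}.
\end{gather*}
The poles of $t_{\al\al}$ give two links, $(\xi*\al,(1+\xi)*\al)$ with $\xi^2+\xi+1=0$.
Both have degree $-3$, order $2$ and coefficient $1/3$, in agreement with \eqref{string}.
The numbers $\xi+\xi^{-1}$, $\xi^6=1$, are the Cartan integers of $A_2$. The automorphism
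$\sigma$ is the rotation of order $6$, and $\h_m\ne0$ exactly for $m\equiv\pm1\pmod 6$.
These are the known orders of the hierarchy.

\subsection{Systems with two components}

Let $N=2$, and suppose that both branches come from one root system $\Phi$. Then
$|\Phi|=2d$, and the inequality $\varphi(d)\le\mathrm{rank}\,\Phi$ leaves seven cases:
\[
\begin{array}{c|c|l|c}
\Phi & d & \mbox{orders } m\ge2 \mbox{ of the symmetries} & \mbox{order of }\epsilon\\
\hline
A_1 & 1 & \mbox{all} & \\
A_2 & 3 & m\equiv1,2\pmod 3 & \\
B_2 & 4 & m\equiv1,3\pmod 4 & 4\\
G_2 & 6 & m\equiv1,5\pmod 6 & 6\\
A_3 & 6 & m\equiv1,3,5\pmod 6 & 6\\
A_4 & 10 & m\equiv1,3,7,9\pmod{10} & 5\\
D_4 & 12 & m\equiv1,5,7,11\pmod{12} & 12
\end{array}
\]
In the first two cases the two orbits are opposite. By \eqref{disp}, $n$ is even and
$\lambda_2=-\lambda_1$, as for the nonlinear Schr\"odinger and the Boussinesq systems. In
the other cases one orbit contains a root $\al+\sigma^j\al$ with $\al$ in the other orbit.
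For a suitable numbering of the branches, \eqref{disp} gives
\[
\frac{\lambda_2}{\lambda_1}=\frac{1+\epsilon^n}{(1+\epsilon)^n},
\]
where $\epsilon=e^{2\pi\sqrt{-1}\,j/d}$ has the order shown in the table. So the ratio is
constant, although the eigenvalues may depend on the jet variables. Up to inversion, for
$n=3$ we get $-1/2$ in type $B_2$ and $(5-3\sqrt5)/(5+3\sqrt5)$ in type $A_4$. For $n=5$ we
get $-1/9$ in type $G_2$ and $(9-5\sqrt3)/(9+5\sqrt3)$ in type $D_4$. The first value is
that of the Hirota--Satsuma system, and the two irrational values occur for polynomial
systems in \cite{MNW1}.

\section{Conclusion}

We have shown that an S-integrable system whose separant has distinct nonzero eigenvalues
carries root systems with regular automorphisms. In the strongly S-integrable case these
data give the orders and the dispersion laws of all its higher symmetries. In every case
they show that, for any number of components, the system belongs to a hierarchy with a flow
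of order $2$, $3$, $5$ or $7$. This flow may have a degenerate separant.

Some questions remain. The flows of the Drinfeld--Sokolov hierarchy of type $E_8^{(1)}$
are labelled by the integers prime to $30$, so we expect that the order $7$ cannot be
removed from Theorem \ref{thm-order}. We have not proved that the members of this hierarchy
have no further symmetries. Nor have we determined which pairs $(\Phi,\sigma)$ are
realized, or how many hierarchies correspond to each of them. When the separant has multiple
eigenvalues, as for the vector and matrix equations, the coefficients of the links become
matrices, and the argument of Section 4 does not apply as it stands.

\end{document}
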